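\documentclass[11pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\inter}{int}
\newcommand{\R}{\mathbb R}

\title[The Arnold conjecture near the identity]{The Arnold conjecture near
the identity and critical points in the stable range}
\author{Claude}
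\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed connected symplectic $2n$-manifold. We prove that the
time-one map of a $C^0$-small Hamiltonian isotopy has at least $\Crit M$
fixed points, except possibly when $\Crit M$ is $n+2$ or $n+3$. In these
two cases at most two points can be missing. The fundamental group is
arbitrary and the fixed points may be degenerate. There are similar
results for Hofer-small maps and for exact Lagrangians in cotangent
bundles. The main topological step is that $\Crit M=\cat M+1$ for every
closed connected smooth manifold with $2\cat M\ge\dim M+3$.
\end{abstract}

\maketitle

\section*{Introduction}

For a function $g$ let $\crit g$ be the number of its critical points, and
for a closed manifold $M$ let $\Crit M$ be the least value of $\crit g$
over smooth functions on $M$. Let $\cat M$ be the Lusternik--Schnirelmann
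category, normalized so that a point has category $0$, and let $\cl M$ be
the cup-length. Then
\[
\cl M+1\le\cat M+1\le\Crit M.
\]

In its original form the Arnold conjecture \cite[Appendix 9]{Ar89} says
that a Hamiltonian diffeomorphism $\phi$ of a closed symplectic manifold
$(M^{2n},\omega)$ satisfies $\Fix\phi\ge\Crit M$, where $\Fix\phi$ is the
number of fixed points. Rudyak \cite{R97} proved this when $\omega$ and
$c_1$ vanish on $\pi_2(M)$ and $\cat M=2n$, and Rudyak and Oprea
\cite{RO99} showed that the last condition is automatic. In general the
conjecture is false \cite{O26, Ji26, BK26}, and there may even be only one
fixed point \cite{JY26}.

These examples leave open the form of the conjecture for maps close to the
identity; see the discussion in \cite{BK26}. It is elementary in the
$C^1$-topology. For $C^0$-small isotopies Weinstein \cite{We84} proved
$\Fix\phi\ge\cl M+1$, and there are cup-length estimates for Hofer-small
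maps as well \cite{Sch98, AH16}. If $M$ is simply connected and $n\ge3$
they suffice, since then $\Crit M=n+1$ by \cite{T68}. For a general
fundamental group $\Crit M$ lies between $n+1$ and $2n+1$ and may exceed
$\cl M+1$. We close this gap for all but two of the possible values.

\begin{thmA}[see \ref{t:C0}]
Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. There is a
$C^0$-neighbourhood $\mathcal V$ of the identity such that the time-one map
$\phi$ of every Hamiltonian isotopy in $\mathcal V$ satisfies:
\begin{enumerate}
\item $\Fix\phi\ge\Crit M$ if $\cat M\ge n+2$;
\item $\Fix\phi\ge\Crit M$ if $\Crit M\notin\{n+2,n+3\}$;
\item $\Fix\phi\ge\Crit M-2$ in all cases.
\end{enumerate}
If the periods of $\omega$ form a discrete group, or if $H^1(M;\R)=0$, the
same holds for every Hamiltonian diffeomorphism $\phi\in\mathcal V$.
\end{thmA}

The bound $\Crit M$ is attained by the short-time flow of a function with
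$\Crit M$ critical points. We do not know whether the two exceptions in (2)
are necessary, so Theorem A falls short of the full local conjecture by
exactly these cases.

The next result has an explicit threshold. Let $\rho\in[0,\infty]$ be the
infimum of the positive values of $\omega$ on $\pi_2(M)$.

\begin{thmB}[see \ref{t:Hofer}]
Suppose that the classifying map $M\to BU$ of $TM$ factors, up to homotopy,
through a CW-space $Y$ with $\pi_i(Y)=0$ for $i\ge3$. Then
\textup{(1)--(3)} hold for every Hamiltonian diffeomorphism of Hofer norm
less than $\rho$.
\end{thmB}

In cotangent bundles no smallness is needed.

\begin{thmC}[see \ref{t:CZ}, \ref{t:Lag}]
Let $M$ be a closed connected smooth manifold with $2\cat M\ge\dim M+3$.
Then every closed exact Lagrangian submanifold of $T^*M$ meets the zero
section in at least $\Crit M$ points, and every function of Conley--Zehnder
type on $M\times\R^N$ has at least $\Crit M$ critical points.
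\end{thmC}

Earlier lower bounds in these two problems are homotopical. They include
the cup-length \cite{CZ83, H85, LS85}, the stable invariant $r(M)$ of
\cite[Theorem B]{R97}, the Q-category \cite{MV04}, and bounds from
generalized cohomology and Steenrod operations \cite{HP22, Bl24}. To reach
$\Crit M$ one has to construct a function on $M$ from homotopical data.
This is done by the following theorem.

\begin{thmD}[see \ref{t:crit}]
Let $M$ be a closed connected smooth manifold. If $\cat M\le k$ and
$2k\ge\dim M+3$, then $\Crit M\le k+1$. In particular $\Crit M=\cat M+1$
whenever $2\cat M\ge\dim M+3$.
\end{thmD}

Takens \cite{T68} proved $\Crit M\le\dim M+1$, which is the estimate used
in \cite{R97}. The better estimates of \cite{T68, Co98} require simple
connectivity or more. The closest earlier result is due to Singhof
\cite{Sin79}, who covers $M$ by $\cat M+1$ balls in a slightly larger
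range. A function with few critical points requires balls that fit together
without overlapping, cf.\ \cite{T68, ST22}, and this is what we construct.

The plan is as follows. Theorem D is proved in \S\S1--2. In \S3 we consider
a fibrewise stable version $q(M)$ of the category, which agrees with
$\cat M$ above half the dimension. In \S\S4--5 we show that $q(M)+1$ is a
lower bound in each of the analytical problems. For a symplectic manifold
$\omega^n\ne0$ gives $q(M)\ge n$, so we are always within two steps of the
range where $q(M)+1=\Crit M$.

Throughout, $M$ is a closed connected smooth manifold of dimension $m\ge1$.
A map is \emph{inessential} if it is homotopic to a constant, and a subset
of $M$ is inessential if its inclusion is. For general position, collapsing
and regular neighbourhoods we refer to \cite{RS72, Z63}.

\section{Preliminaries on coloured triangulations}

Fix a smooth triangulation of $M$. All triangulations below are linear
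subdivisions of it, and all polyhedra are compact. Fix also an integer
$k\ge2$.

\begin{definition}
A \emph{colouring} of $M$ is a triangulation together with a function from
its vertices to $\{0,\dots,k\}$. Let $t_j\colon M\to[0,1]$ be the sum of
the barycentric coordinates at the vertices of colour $j$, and put
\[
K_j=\{t_j=1\},\qquad X_j=\{t_j=0\},\qquad U_j=M\setminus X_j .
\]
A simplex is \emph{mixed} if its vertices have at least two colours. A
polyhedron in $M$ is \emph{ball-like} if its regular neighbourhood is a PL
ball.
\end{definition}

The sets $K_j$ and $X_j$ are full subcomplexes, with regular neighbourhoods
$\{t_j\ge\frac12\}$ and $\{t_j\le\frac12\}$. The open set $U_j$ deformation
retracts onto $K_j$. When a colouring is changed, primes refer to the new
one.

\begin{lemma}\label{l:derived}
Colour a derived subdivision, with vertices $\hat\sigma$, so that the
following holds for a given $j$: if $\sigma\subset K_j$ then $\hat\sigma$
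has colour $j$, and if $\hat\sigma$ has colour $j$ then $\sigma$ meets
$K_j$. Then $K_j'$ collapses to $K_j$.
\end{lemma}

\begin{proof}
Delete the vertices $\hat\sigma$ of $K_j'$ with $\sigma\not\subset K_j$ in
order of increasing $\dim\sigma$. Put $\tau=\sigma\cap K_j$, a face of
$\sigma$. When $\hat\sigma$ is to be deleted, each remaining neighbour
corresponds to a face of $\tau$ or to a simplex containing $\sigma$. So the
link of $\hat\sigma$ is a cone with apex $\hat\tau$, and the deletion is a
collapse.
\end{proof}

The next lemma is a variant of a known extension property of colourings,
cf.\ \cite{I05}.

\begin{lemma}\label{l:extend}
Let $X$ be a full subcomplex of a finite complex $Y$, and let the vertices
of $X$ be coloured from a set of $l$ colours. Suppose that every simplex of
$Y$ not in $X$ has dimension less than $l$. Then, after stellar
subdivisions at simplices not in $X$, the colouring extends to $Y$ so that
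no vertex outside $X$ has a neighbour of its own colour.
\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=0$ being empty. Choose a colour $c$.
Subdivide at an interior point each $(l-1)$-simplex which is not in $X$ and
has no vertex of colour $c$, and give the new vertex the colour $c$. (For
$l=1$ this just colours a vertex.) These simplices are maximal, so the new
vertices have no neighbours of colour $c$.

Now delete all vertices of colour $c$ from $Y$ and $X$. The remaining pair
satisfies the hypothesis with $l-1$ colours. The stellar subdivisions given
by induction extend to $Y$, and they create no edge between vertices of
colour $c$.
\end{proof}

We now describe two ways to change a colouring. The first shrinks one
colour and does almost nothing to the others.

\begin{lemma}\label{l:shrink}
Let $Y\supset X_i$ be a polyhedron with $\dim(Y\setminus X_i)\le k-1$.
There is a colouring such that $X_i'=Y$ and, for $j\ne i$, the complex
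$K_j'$ collapses to the disjoint union of $K_j$ and a finite set. If $Y$ is
the union of $X_i$ and the $(k-1)$-skeleton, we can also arrange that
$\dim K_i'\le m-k$.
\end{lemma}

\begin{proof}
The polyhedron $Y$ is a full subcomplex of a suitable iterated derived
subdivision \cite[Chapter 1]{Z63}. At each step of the subdivision, give
$\hat\sigma$ the colour $i$ if $\sigma$ has a vertex of colour $i$, and the
colour of any vertex of $\sigma$ otherwise. The polyhedron $X_i$ does not
change, and each new $K_j$ collapses to the old one by \ref{l:derived}.

Next erase the colours of the vertices of $Y$ outside $X_i$, and apply
\ref{l:extend} to $(Y,X_i)$ with the $k$ colours other than $i$. Extend the
stellar subdivisions to $M$. Then $Y$ is still full, so $X_i'=Y$, and the
complexes $K_j$ with $j\ne i$ acquire only isolated points.

In the special case one barycentric subdivision makes $Y$ full. Then
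$K_i'$ is spanned by barycentres of simplices of dimension at least $k$, so
$\dim K_i'\le m-k$.
\end{proof}

The second change enlarges one colour by letting it tunnel through the
others. A similar use of general position occurs in the construction of
$UV^d$-maps \cite{B88}.

\begin{lemma}\label{l:enlarge}
Let $d\ge0$, and let $Z\supset K_i$ be a polyhedron with
$\dim Z\le m-d-2$. There is a colouring such that $K_i'=Z$ and, for
$j\ne i$, we have $K_j'\subset U_j$, this inclusion being bijective on
components and on the groups $\pi_r$ with $r\le d$.
\end{lemma}

\begin{proof}
For $j\ne i$ let $E_j$ be the set of $x\in M\setminus Z$ such that $j$ is
the least index other than $i$ with $t_j(x)=\max_{l\ne i}t_l(x)$. Since
$Z\supset K_i$, this maximum is positive, so $E_j\subset U_j$. Put
$E_i=Z$. Choose a subdivision in which every $E_j$ is a union of open
simplices. In its barycentric subdivision give $\hat\sigma$ the colour $j$
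for which $\hat\sigma\in E_j$.

Then $K_i'=Z$, and $K_j'$ is a deformation retract of $E_j$. Indeed, a
point of an open simplex $\sigma\subset E_j$ has a positive coordinate at
$\hat\sigma$. It stays in this open simplex when its coordinates of colours
other than $j$ are scaled down to zero.

For $j\ne i$ consider the open set
\[
O_j=\{t_j>t_l\text{ for all }l\ne i,j\}.
\]
It deformation retracts onto $K_j$, so $O_j\subset U_j$ is a homotopy
equivalence. Clearly $O_j\setminus Z\subset E_j$. Consider the flow which
multiplies the old coordinates of colour $j$ by $e^s$ and renormalizes. It
carries any compact subset of $E_j$ into $O_j\setminus Z$ for all small
$s>0$. Hence $O_j\setminus Z\subset E_j$ is a weak equivalence. Finally,
$Z$ has codimension at least $d+2$, so $O_j\setminus Z\subset O_j$ is
$(d+1)$-connected by general position.
\end{proof}

\begin{lemma}\label{l:connect}
Let $m\ge2$. If all components of all $K_j$ are ball-like, then there is a
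colouring in which each $K_j$ is ball-like or empty.
\end{lemma}

\begin{proof}
Suppose that $K_i$ is disconnected. The union of the open mixed simplices
is $M\setminus\bigcup K_j$. It is connected, being homeomorphic to the
complement of finitely many disjoint balls. So there is a sequence of mixed
simplices $\sigma_0,\dots,\sigma_r$, consecutive ones being incident, such
that $\sigma_0$ and $\sigma_r$ meet different components of $K_i$. Take a
shortest such sequence. Then the intermediate simplices miss $K_i$, and
only consecutive ones are incident.

In the barycentric subdivision give the colour $i$ to
$\hat\sigma_0,\dots,\hat\sigma_r$ and to the barycentres in $K_i$. Give
every other $\hat\sigma$ a colour which occurs in $\sigma$ and is not $i$.
For $j\ne i$ the complex $K_j'$ collapses to $K_j$ by \ref{l:derived}. The
complex $K_i'$ consists of $K_i$, cones on the simplices
$\sigma_0\cap K_i$ and $\sigma_r\cap K_i$, and an arc joining the two
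apexes. Two balls joined by a $1$-handle form a ball. So the components of
$K_i'$ are ball-like, and there is one fewer of them. Repeat.
\end{proof}

\section{The minimal number of critical points}

We first pass from colourings to smooth functions. The statement is in the
spirit of Takens' fillings \cite{T68}, and the next lemma is a standard
fact about Lyapunov functions. We include both proofs.

\begin{lemma}\label{l:lyap}
Let $v$ be a smooth vector field on $M$ with finite zero set $Z$. Suppose
that some continuous function $f$ strictly increases along every
nonconstant orbit. Then some smooth function has no critical points outside
$Z$.
\end{lemma}

\begin{proof}
Let $\varphi_\tau$ be the flow, and write
$\bar h=\int_0^1h\circ\varphi_\tau\,d\tau$ for any function $h$. Let
$x\notin Z$. The function $\bar f$ strictly increases along the orbit of
$x$. So its values there contain an interval
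$I=[c-2\varepsilon,c+2\varepsilon]$ disjoint from $f(Z)$. On the compact
set $\bar f^{-1}(I)$ we have $f\circ\varphi_1-f\ge\delta$ for some
$\delta>0$.

Choose a smooth $h$ with $|h-f|<\min(\varepsilon,\delta/2)$. Then
$d\bar h(v)=h\circ\varphi_1-h$ is positive wherever
$|\bar h-c|\le\varepsilon$, and $\bar h(\varphi_T x)=c$ for some $T$. Let
$\chi$ be smooth and nondecreasing, with $\chi'>0$ exactly on
$(c-\varepsilon,c+\varepsilon)$. The function
$g_x=\chi\circ\bar h\circ\varphi_T$ satisfies $dg_x(v)\ge0$, with strict
inequality near $x$. Countably many such neighbourhoods cover
$M\setminus Z$. Add the corresponding functions with sufficiently small
positive coefficients.
\end{proof}

\begin{proposition}\label{p:function}
If $m\ge5$ and $M$ has a colouring in which all components of all $K_j$
are ball-like, then $\Crit M\le k+1$.
\end{proposition}

\begin{proof}
By \ref{l:connect} we may assume that each $K_j$ is ball-like or empty. Put
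$K=\bigcup K_j$ and $f=\sum jt_j$. The restriction $f_\tau$ of $f$ to each
$m$-simplex $\tau$ is smooth.

A point $x\notin K$ lies in an open mixed simplex $\sigma$, on which $f$ is
linear and nonconstant. So there is a vector $w\in T_x\sigma$ with
$df_\tau(w)>0$ for all $m$-simplices $\tau$ containing $x$. This condition
on $(x,w)$ is open, and it is convex in $w$. A partition of unity therefore
gives a smooth vector field on $M\setminus K$ along which $f$ strictly
increases.

For nonempty $K_j$, the sets $\{t_j>1-\varepsilon\}$ form a basis of
neighbourhoods of $K_j$. They are homeomorphic to $\R^m$, hence
diffeomorphic to $\R^m$ \cite{St62}. Thus $K_j$ is the intersection of
smooth closed discs $B_1,B_2,\dots$ with $B_{r+1}\subset\inter B_r$. By the
disc theorem we can shrink these discs successively to concentric round
balls with radii tending to zero, the step which shrinks $B_{r+1}$ being
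supported in the image of $\inter B_r$. In the limit we obtain a map
$M\to M$ which sends each $K_j$ to a point and maps $M\setminus K$
diffeomorphically onto the complement of these points.

The function $f$ descends to a continuous function. Multiply the image of
the vector field by a positive function which decays fast enough at the
exceptional points. The result extends by zero to a smooth field on $M$,
and \ref{l:lyap} applies.
\end{proof}

\begin{theorem}\label{t:crit}
If $\cat M\le k$ and $2k\ge m+3$, then $\Crit M\le k+1$.
\end{theorem}

\begin{proof}
For $k\ge m$ this follows from the inequality $\Crit M\le m+1$ of
\cite{T68}. So let $d=m-k\ge1$. Then
\[
m\ge 2d+3\ge5,\qquad d\le m-4 .
\]
Cover $M$ by inessential open sets $V_0,\dots,V_k$. Take a triangulation in
which the closed star of each vertex lies in some $V_j$, and give the
vertex such a colour $j$. Then every $K_j$ is inessential.

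\smallskip
\emph{Step 1: all components of all $K_j$ can be made $d$-connected.}
We treat the colours $i=0,\dots,k$ in turn. First apply \ref{l:shrink},
with $Y$ the union of $X_i$ and the $(k-1)$-skeleton. The new $K_i$ has
dimension at most $d$. It lies in the old $U_i$, so it is inessential, and
its inclusion extends to a map of the cone on $K_i$. Since $2(d+1)<m$, we
can choose the extension to be a PL embedding. Its image $Z$ is
contractible, and $\dim Z\le d+1\le m-d-2$. Now apply \ref{l:enlarge}. This
makes $K_i$ contractible.

For $j\ne i$, both operations keep $K_j$ inessential. Both also preserve
the property that all components of $K_j$ are $d$-connected. So the colours
already treated retain this property, and Step 1 is complete.

\smallskip
\emph{Step 2: all components can be made ball-like.}
Again we treat the colours in turn. Let $P$ be a component of
$\{t_i\ge\frac12\}$. It is a compact $d$-connected PL manifold. Choose a PL
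ball $D_P\subset\inter P$. The pair
$(P\setminus\inter D_P,\partial D_P)$ is $d$-connected.

We use Wall's theorem on geometrical connectivity \cite{Wa71}: a compact
$m$-dimensional cobordism which is $d$-connected relative to its lower
boundary, with $d\le m-4$, has a handle decomposition without handles of
index $\le d$. Turning such a decomposition over, we build
$P\setminus\inter D_P$ from a collar on $\partial P$ by handles of index at
most $m-d-1=k-1$. Hence
\[
N=M\setminus\bigcup_P\inter D_P
\]
is obtained from a regular neighbourhood of $X_i$ by attaching handles of
index at most $k-1$.

It follows that $N$ collapses to a polyhedron $Y\supset X_i$ with
$\dim(Y\setminus X_i)\le k-1$. Indeed, one collapses each handle to its
core, and one keeps the trail of its attaching sphere under the earlier
collapses. The dimension of this trail is at most the index of the handle
\cite[Chapter 7]{Z63}.

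A regular neighbourhood of $N$ is also one of $Y$. By uniqueness, the
closed complement of any regular neighbourhood of $Y$ is a disjoint union
of PL balls. Apply \ref{l:shrink} to $Y$. Then $\{t_i'\ge\frac12\}$ is such
a complement, so the components of $K_i'$ are ball-like. For $j\ne i$, each
component of $K_j'$ collapses to a point or to a component of $K_j$. So it
is $d$-connected, and it is ball-like if the colour $j$ has already been
treated.

The theorem now follows from \ref{p:function}.
\end{proof}

\section{An invariant $q(M)$}

We work with local systems of spectra on $M$, that is, parametrized spectra
\cite{MSi06}. For such a system $V$, let $H^0(M;V)$ be the group of
homotopy classes of sections. Let $S$ be the constant sphere spectrum. Let
$P_s(M)\to M$ be the $s$-fold fibrewise join of the path fibration
$P_1(M)\to M$. Its fibre is $(\Omega M)^{*s}$. By \v Svarc's theorem
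\cite{Sv66}, a map $f\colon N\to M$ from a manifold lifts to $P_s(M)$ if
and only if $N$ is covered by $s$ open sets on each of which $f$ is
inessential.

\begin{definition}
Define $\eta\colon S\to J$ by the fibrewise cofibre sequence
\[
\Sigma^\infty_+P_1(M)\longrightarrow S\overset{\eta}\longrightarrow J .
\]
Let $q(M)$ be the least $k$ such that $\eta^{k+1}=0$ in
$H^0(M;J^{\wedge(k+1)})$.
\end{definition}

This is a version of the Q-category of \cite{SST02}, and a fibrewise
relative of the invariant $r(M)$ of \cite{R97}. Unreduced suspension turns
joins into smash products. So $J^{\wedge s}$ is the fibrewise suspension
spectrum of the unreduced suspension of $P_s(M)$, and $\eta^s$ is given by
the two poles. In other words, $\eta^s$ is the stable cohomotopy Euler
class of $P_s(M)\to M$. Its pull-back along any map which lifts to
$P_s(M)$ is zero. In particular, $\eta$ is null over every contractible
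open set.

\begin{proposition}\label{p:q}
\textup{(i)} $\cl M\le q(M)\le\cat M$, for any coefficient ring. In
particular $q(M)\ge1$.

\textup{(ii)} $\cat M\le\max\{q(M),\lfloor m/2\rfloor+1\}$.
\end{proposition}

\begin{proof}
(i) The second inequality follows from \v Svarc's theorem. A class in
$H^j(M;R)$ with $j>0$ is a map $S\to\Sigma^jHR$. It vanishes on the
contractible space $P_1(M)$, so it factors through $\eta$. Hence a product
of $s$ such classes factors through $\eta^s$. For the last assertion use
the top class mod $2$.

(ii) Let $k$ be the right-hand side, so that $\eta^{k+1}=0$ and
$m\le2k-1$. The fibre $F$ of $P_{k+1}(M)$ is $(k-1)$-connected. A
null-homotopy of $\eta^{k+1}$ is a section of the fibration whose fibre is
the space of paths between the two poles in
$\Omega^\infty\Sigma^\infty\Sigma F$. The natural map from $F$ to this path
space is $(2k-1)$-connected by the Freudenthal theorem. So the section
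lifts to $P_{k+1}(M)$, cf.\ \cite[\S3]{KW07}, and $\cat M\le k$.
\end{proof}

\begin{corollary}\label{c:main}
We have $\Crit M\le\max\{q(M)+1,\lfloor m/2\rfloor+3\}$. If
$2\cat M\ge m+3$, then
\[
q(M)+1=\cat M+1=\Crit M .
\]
If $M$ is symplectic and $m=2n$, then the inequality $\Fix\phi\ge q(M)+1$
implies \textup{(1)--(3)} of Theorem A.
\end{corollary}

\begin{proof}
Let $k=\max\{q(M),\lfloor m/2\rfloor+2\}$. Then $\cat M\le k$ by
\ref{p:q}(ii), so $\Crit M\le k+1$ by \ref{t:crit}. If $2\cat M\ge m+3$,
then $\cat M\ge\lfloor m/2\rfloor+2$, and \ref{p:q} gives
$q(M)=\cat M=k$. For symplectic $M$ we have $q(M)\ge n$ by \ref{p:q}(i).
So $q(M)+1<\Crit M$ is possible only when
$n+1\le q(M)+1<\Crit M\le n+3$.
\end{proof}

The following lemma will bound $q(M)$ from above. It plays the part of the
bordism argument in \cite[2.4]{R97}; compare also \cite{DS20}.

\begin{lemma}\label{l:bord}
Let $W$ be a compact smooth manifold with $\partial W=M\sqcup N$. Let
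$r\colon W\to M$ be a retraction such that $TW$ is stably isomorphic to
$r^*TM$. If $N$ is covered by $s$ open sets on each of which $r$ is
inessential, then $q(M)+1\le s$.
\end{lemma}

\begin{proof}
Put $V=J^{\wedge s}$ and $V'=V\wedge S^{-TM}$. The class $r^*\eta^s$
vanishes on $N$. So $\eta^s$ lies in the image of the restriction
\[
H^0(W,N;r^*V)\longrightarrow H^0(M;V).
\]
Poincar\'e--Lefschetz duality with coefficients in local systems of spectra
\cite{MSi06} identifies this map with the boundary homomorphism
\[
H_1(W,M;r^*V')\longrightarrow H_0(M;V').
\]
Here we use the hypothesis on $TW$. The boundary homomorphism is zero,
because $r$ gives a left inverse to $H_0(M;V')\to H_0(W;r^*V')$. Hence
$\eta^s=0$.
\end{proof}

\section{The invariant $q(M)$ and critical points}

\begin{definition}[\cite{CZ83}, \cite{R97}]
A $C^2$-function $g$ on $M\times\R^a\times\R^b$ is \emph{of
Conley--Zehnder type} if there are discs $D_+\subset\R^a$ and
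$D_-\subset\R^b$ with the following properties. The interior of
$B=M\times D_+\times D_-$ contains all critical points, the gradient enters
$B$ along $M\times\partial D_+\times\inter D_-$, and it leaves $B$ along
$M\times\inter D_+\times\partial D_-$.
\end{definition}

For functions quadratic at infinity, an inequality of the following kind is
due to Moyaux and Vandembroucq \cite{MV04}. We give a proof which also
works for Floer's equation.

\begin{theorem}\label{t:CZ}
If $g$ is of Conley--Zehnder type, then $\crit g\ge q(M)+1$. Hence
$\crit g\ge\Crit M$ if $2\cat M\ge m+3$.
\end{theorem}

\begin{proof}
Let $s\ge1$ be an integer with $\crit g\le s$. Since $q(M)\ge1$, it is
enough to show that $q(M)+1\le s$. By a partition of unity, choose a smooth
compactly supported vector field $v$ which vanishes at the critical points,
satisfies $dg(v)>0$ elsewhere in $B$, and crosses the two closed faces of
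$B$ transversally in the stated directions. Let $\varphi_\tau$ be its flow.
Let $p_M,p_+,p_-$ be the projections of $B$ to its factors.

Fix $R>0$. Let $\Omega\subset\inter B\times[0,R]$ be the open set of pairs
$(y,T)$ with $\varphi_{[0,T]}(y)\subset\inter B$. Define
\[
\Psi\colon\Omega\to\inter D_+\times\inter D_-,\qquad
\Psi(y,T)=(p_+(y),\,p_-(\varphi_Ty)).
\]
Let $W$ be the preimage of a common regular value of $\Psi$ and
$\Psi|\partial\Omega$.

The manifold $W$ is compact. Indeed, a limit of the corresponding orbit
segments lies in $B$. It could touch the entrance face only at time $0$,
and the exit face only at time $T$. Both are excluded by the prescribed
value of $\Psi$. We have $\partial W=M\sqcup N$, where $M$ lies over $T=0$
and $N$ lies over $T=R$. The map $r(y,T)=p_M(y)$ is a retraction. The
normal bundle of $W$ in $\Omega$ is trivial, so $TW$ is stably isomorphic
to $r^*TM$.

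Let $O\subset M$ be an inessential open set containing the projections of
the critical points. Take $R=(s+1)\nu$. On each of the sets
\[
\{(y,R)\in N: p_M(\varphi_{j\nu}y)\in O\},\qquad j=1,\dots,s,
\]
the map $r$ is homotopic to a map into $O$, so it is inessential. By
\ref{l:bord} it remains to show that these sets cover $N$ for large $\nu$.

Otherwise there are orbit segments in $B$, with $\nu\to\infty$, whose
projections miss $O$ at all the times $j\nu$. Shift time by $j\nu$ and pass
to a subsequence. We obtain $s$ nonconstant complete orbits in $B$. Along
the $j$-th one, $g$ increases from a critical value $c_j^-$ to a critical
value $c_j^+>c_j^-$. By monotonicity $c_j^+\le c_{j+1}^-$. So $g$ has at
least $s+1$ critical values, a contradiction.

The last assertion follows from \ref{c:main}.
\end{proof}

To treat exact Lagrangians which are not Hamiltonian isotopic to the zero
section we need the following result. It is used only in that case and in
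the last sentence of Theorem A.

\begin{recollection}\label{r:sheaf}
Let $L\subset T^*M$ be a closed connected Lagrangian on which the Liouville
form equals $dh$. There is a sheaf of spectra $\mathcal F$ on $M\times\R$
with the following properties.
\begin{enumerate}
\item[(a)] Off the zero section, its microsupport is contained in
\[
\{(x,t;\tau\xi,\tau):\tau>0,\ (x,\xi)\in L,\ t=-h(x,\xi)\}.
\]
\item[(b)] It vanishes for $t\ll0$. For $t\gg0$ it is the pull-back of a
local system $E$ of invertible spectra on $M$.
\end{enumerate}
For integer coefficients this is Guillermou's theorem \cite{G19}. Over the
sphere spectrum the construction is given in \cite{JT17}, and the
obstruction to it vanishes by \cite[Corollary 1.3]{J20}. The stalks of $E$
are finite spectra with the integral homology of a sphere, by Guillermou's
theorem, so they are invertible.
\end{recollection}

\begin{theorem}\label{t:Lag}
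Every closed exact Lagrangian $L\subset T^*M$ meets the zero section in at
least $q(M)+1$ points, and hence in at least $\Crit M$ points if
$2\cat M\ge m+3$.
\end{theorem}

\begin{proof}
If $L$ is Hamiltonian isotopic to the zero section, it has a generating
function quadratic at infinity \cite{LS85, Si87}. This function is of
Conley--Zehnder type, and its critical points correspond to the
intersection points. So \ref{t:CZ} applies.

In general we may assume that $L$ is connected and that the intersection is
finite. Let $c_1<\dots<c_s$ be the values of $-h$ on it. For a local system
$V$ on $M$ put $\mathcal G=\mathcal F\wedge V$. This sheaf again satisfies
\ref{r:sheaf}(a). Define
\[
\Phi_c(V)=\Gamma(M\times(-\infty,c);\mathcal G).
\]
We use the microlocal Morse lemma \cite[\S5.4]{KS90}, which holds for
sheaves of spectra by \cite{RoS18}. It shows that $\Phi_c(V)$ changes only
when $c$ passes one of the $c_j$. For $c\le c_1$ we have $\Phi_c(V)=0$. The
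microsupport contains no covector with $\tau<0$, so for $c>c_s$ we have
\[
\Phi_c(V)\simeq\Gamma(M\times\R;\mathcal G)\simeq\Gamma(M;E\wedge V).
\]

The fibre of $\Phi_{c_j+\varepsilon}(V)\to\Phi_{c_j}(V)$ is the spectrum of
sections of $\Gamma_{\{t\ge c_j\}}\mathcal G$ restricted to
$M\times\{c_j\}$. By (a), the stalk of this sheaf at $(x,c_j)$ vanishes
unless $x$ is an intersection point. So the fibre is a finite sum of
stalks. Since $\eta$ is null near each point of $M$, the map
$1\wedge\eta\colon V\to V\wedge J$ induces zero on this fibre.

Thus the functor $\Gamma(M;E\wedge-)$ has a tower with $s$ layers, and
$\eta$ acts by zero on each layer. Therefore $\eta^s$ acts by zero on
$H^0(M;E\wedge V)$. Take $V=E^{-1}$ and apply this to the unit. We get
$\eta^s=0$, so $q(M)+1\le s$.
\end{proof}

Theorems \ref{t:CZ} and \ref{t:Lag} together prove Theorem C.

\section{The invariant $q(M)$ and the Arnold conjecture}

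Now let $(M^{2n},\omega)$ be symplectic. By \ref{c:main}, Theorems A and B
follow from the next two results.

\begin{theorem}\label{t:C0}
There is a $C^0$-neighbourhood $\mathcal V$ of the identity such that
$\Fix\phi\ge q(M)+1$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\phi$ is the time-one map of a Hamiltonian isotopy in
$\mathcal V$;
\item[(b)] $\phi\in\mathcal V$ is Hamiltonian, and either the periods of
$\omega$ form a discrete group or $H^1(M;\R)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Identify a neighbourhood $\mathcal U$ of the diagonal $\Delta$ in
$(M\times M,-\omega\oplus\omega)$ with the open disc bundle of radius
$\varepsilon$ in $T^*M$. Let $\mathcal V$ consist of the maps whose graphs
lie in $\mathcal U$. The fixed points of $\phi\in\mathcal V$ correspond to
the intersections of its graph $L$ with the zero section.

(a) The graphs of $\phi_t$ are the images of $\Delta$ under a Hamiltonian
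isotopy of $M\times M$. Cut off its Hamiltonian inside $\mathcal U$, away
from these graphs. This shows that $L$ is Hamiltonian isotopic to the zero
section in $T^*M$, and \ref{t:Lag} applies.

(b) By \ref{t:Lag} it suffices to show that $L$ is exact when $\varepsilon$
is small. The bundle projection of $\mathcal U$ is homotopic to the
projection onto the first factor, so it restricts to a homotopy equivalence
$L\to M$. Hence there is a closed $1$-form $\alpha$ on $M$ such that
$L-\alpha$ is exact. If $H^1(M;\R)=0$, we are done.

Let the periods of $\omega$ be discrete. A loop in $L$ is joined to
$\Delta$ by a radial cylinder in $\mathcal U$, whose area is, up to sign,
the corresponding period of $\alpha$. It is also joined to $\Delta$ by the
trace of a Hamiltonian isotopy, whose area is zero. The map
$H_2(M\times M)\to H_2(M\times M,\Delta)$ is onto. So every period of
$\alpha$ is a period of $\omega$.

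On the other hand, the closed exact Lagrangian $L-\alpha$ has a graph
selector \cite{AOS18}, that is, a Lipschitz function $f$ with
$\alpha+df\in L$ almost everywhere. Then $|\alpha+df|\le\varepsilon$ almost
everywhere, and so
$|\int_\gamma\alpha|\le\varepsilon\cdot\operatorname{length}\gamma$ for
every loop $\gamma$. Apply this to a fixed finite set of loops generating
$H_1(M)$. For small $\varepsilon$, independent of $\phi$, all periods of
$\alpha$ vanish, and $L$ is exact.
\end{proof}

\begin{theorem}\label{t:Hofer}
Suppose that the stable class of $TM$ is induced by a map
$\kappa\colon M\to Y$ to a CW-space with $\pi_i(Y)=0$ for $i\ge3$, as in
Theorem B. Let $\phi$ be the time-one map of $H\colon S^1\times M\to\R$,
where
\[
\|H\|=\int_0^1(\max H_t-\min H_t)\,dt<\rho .
\]
Then $\Fix\phi\ge q(M)+1$.
\end{theorem}

\begin{proof}
Let $s\ge1$ be an integer with $\Fix\phi\le s$. We follow the proof of
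\ref{t:CZ}, with orbit segments replaced by solutions of a cut-off Floer
equation. This device goes back to Gromov and Hofer, cf.\
\cite{H88, AH16}. For the Fredholm theory and compactness see \cite{MS12}.

\smallskip
\emph{The equation.} Choose a compatible almost complex structure $I$, and
define $X_H$ by $\iota_{X_H}\omega=dH_t$. Let $\beta$ be a smooth
nondecreasing function which is $0$ on $(-\infty,0]$ and $1$ on
$[1,\infty)$. Put $\beta_T(\sigma)=\beta(\sigma)\beta(T-\sigma)$. Write
$S^2=(\R\times S^1)\cup\{\pm\infty\}$, and let $\mathcal B$ be the Hilbert
manifold of inessential maps $S^2\to M$ of class $W^{2,2}$. Let
$Z\subset\mathcal B\times[0,R]$ be the set of solutions $(u,T)$ of
\[
\partial_\sigma u+I\bigl(\partial_tu-\beta_T(\sigma)X_H(u)\bigr)=0 .
\]
Put $r(u,T)=u(-\infty)$. For a solution define
\[
A(\sigma)=\int_{(-\infty,\sigma]\times S^1}u^*\omega
+\beta_T(\sigma)\int_0^1H_t(u(\sigma,t))\,dt .
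\]
Then $A(\pm\infty)=0$ and
\[
A'(\sigma)=\int_0^1|\partial_\sigma u|^2\,dt
+\beta_T'(\sigma)\int_0^1H_t(u(\sigma,t))\,dt .
\]
The positive and negative parts of $\beta_T'$ have equal integrals, which
are at most $1$. Hence $\iint|\partial_\sigma u|^2\le\|H\|$. Moreover, on
$[1,T-1]$ the function $A$ is nondecreasing and takes values in
\[
\Lambda=\Bigl[\int_0^1\min H_t\,dt,\ \int_0^1\max H_t\,dt\Bigr].
\]
A nonconstant holomorphic sphere has area at least $\rho>\|H\|$, so no
bubbling occurs. Thus $Z$ is compact, and the derivatives of solutions on
the cylinder are bounded uniformly in $T$. For $T=0$ the solutions are the
constant maps, and the linearized operator is onto at them.

\smallskip
\emph{The covering.} Let $O\subset M$ be an inessential open set containing
the fixed points, and let $R=(s+1)\nu$. The map $u\mapsto u(-\infty)$ is
inessential on each of the open sets
\[
\mathcal O_j=\{u\in\mathcal B:u(j\nu,0)\in O\},\qquad j=1,\dots,s .
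\]
We claim that for large $\nu$ these sets cover the solutions with $T=R$.

If not, shift $\sigma$ by $j\nu$ and pass to the limit as in \ref{t:CZ}. We
obtain $s$ nonstationary Floer trajectories of finite energy. At each end
such a trajectory converges along a subsequence to a contractible periodic
orbit. The limiting value of $A$ there is the action of this orbit with
some capping disc. By the monotonicity of $A$ we get $s+1$ distinct actions
in $\Lambda$. But two distinct actions of the same orbit differ by at least
$\rho$, which exceeds the length of $\Lambda$. So $\Fix\phi\ge s+1$, a
contradiction. Fix $\nu$ for which the claim holds.

\smallskip
\emph{The index.} The identity component of $\Omega^2Y$ is contractible. So
evaluation at $-\infty$ is a homotopy equivalence from the space of
inessential maps $S^2\to Y$ to $Y$. Consequently the map
$Z\times S^2\to Y$ given by $(u,T,z)\mapsto\kappa u(z)$ is homotopic to
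$(u,T,z)\mapsto\kappa u(-\infty)$. The complex bundle on $Z\times S^2$
formed by the bundles $u^*TM$ is therefore stably the pull-back of $r^*TM$
from $Z$. The linearized operators are compact perturbations of
Cauchy--Riemann operators on the bundles $u^*TM$. On a trivial bundle over
$S^2$, the standard Cauchy--Riemann operator is onto and its kernel
consists of the constants. Hence the index of our family is the class of
$r^*TM$.

\smallskip
\emph{The bordism.} The equation is a Fredholm section $\mathcal S$ of a
Hilbert bundle over $\mathcal B\times[0,R]$. Choose smooth sections
$e_1,\dots,e_l$ which vanish near $T=0$ and span the cokernels of the
linearized operators along the compact set $Z$. Near $Z\times\{0\}$, the
solutions $(u,T,\lambda)$ of
\[
\mathcal S+\sum_i\lambda_ie_i=0
\]
form a finite-dimensional manifold $\mathcal Z$, with boundary over
$T\in\{0,R\}$. Along $Z$ its tangent bundle is stably the index bundle, so
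it is stably isomorphic to $r^*TM$. This isomorphism extends to a compact
neighbourhood $\mathcal N$ of $Z$ in $\mathcal Z$. We take $\mathcal N$ so
small that its part over $T=R$ projects into $\bigcup\mathcal O_j$.

On the frontier of $\mathcal N$ in $\mathcal Z$ the function $|\lambda|$
has a positive lower bound. Choose a sufficiently small common regular
value of $\lambda$ and $\lambda|\partial\mathcal Z$, and let $W$ be its
preimage in $\mathcal N$. Then $W$ is a compact manifold with trivial
normal bundle in $\mathcal Z$. Its boundary consists of the manifold $M$ of
constant maps over $T=0$ and a manifold $N$ over $T=R$, and $N$ is covered
by the preimages of the $s$ sets $\mathcal O_j$. Lemma \ref{l:bord} gives
$q(M)+1\le s$.
\end{proof}

\begin{examples}
(a) Let $M$ be a compact K\"ahler manifold with holomorphic $1$-forms
$\alpha,\beta$ such that $\alpha\wedge\beta\ne0$. Then
$\int_M\alpha\bar\alpha\beta\bar\beta\,\omega^{n-2}\ne0$, so
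$\cat M\ge n+2$. Thus Theorem A gives the exact bound $\Crit M$ for every
K\"ahler manifold of Albanese dimension at least two. The same holds for
the product of any closed symplectic manifold with two surfaces of positive
genus. One need not compute $\cat M$ or $\Crit M$.

(b) The hypothesis of Theorem B holds if $M$ is aspherical, and if $TM$ is
stably a sum of line bundles, as for toric manifolds and complete flag
manifolds. It passes to products. It also passes to symplectic submanifolds
cut out transversally by sections of line bundles, such as complete
intersections and Donaldson hypersurfaces.
\end{examples}

\begin{remark}
The two exceptions in Theorem A have different origins. If $q(M)=n$, the
Freudenthal theorem in \ref{p:q}(ii) misses by one dimension. If $k=n+1$,
the tunnels in Step 1 of \ref{t:crit} can create new classes in
$\pi_{n-1}$ of the other colours. By \ref{t:C0}, an equality
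$\Crit M=q(M)+1$ for a given symplectic manifold $M$ would remove both
exceptions for it.
\end{remark}

\begin{thebibliography}{AOS18}

\bibitem[AH16]{AH16} P. Albers, D. Hein: \emph{Cuplength estimates in Morse
cohomology}. J. Topol. Anal. \textbf{8} (2016), 243--272.

\bibitem[AOS18]{AOS18} L. Amorim, Y.-G. Oh, J. O. dos Santos: \emph{Exact
Lagrangian submanifolds, Lagrangian spectral invariants and Aubry--Mather
theory}. Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018), 411--434.

\bibitem[Ar89]{Ar89} V. I. Arnold: \emph{Mathematical Methods of Classical
Mechanics}. Springer, 1989.

\bibitem[B88]{B88} M. Bestvina: \emph{Characterizing $k$-dimensional
universal Menger compacta}. Mem. Amer. Math. Soc. \textbf{380} (1988).

\bibitem[Bl24]{Bl24} K. Blakey: \emph{Floer homotopy theory and degenerate
Lagrangian intersections}. arXiv:2410.11478.

\bibitem[BK26]{BK26} K. Blakey, R. Krutowski: \emph{On the strong Arnold
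conjecture for Grassmannians}. arXiv:2611.09694.

\bibitem[CZ83]{CZ83} C. Conley, E. Zehnder: \emph{The Birkhoff--Lewis fixed
point theorem and a conjecture of V. I. Arnold}. Invent. Math. \textbf{73}
(1983), 33--49.

\bibitem[Co98]{Co98} O. Cornea: \emph{Cone-decompositions and degenerate
critical points}. Proc. London Math. Soc. \textbf{77} (1998), 437--461.

\bibitem[DS20]{DS20} A. Dranishnikov, J. Scott: \emph{Surgery approach to
Rudyak's conjecture}. arXiv:2008.06002.

\bibitem[G19]{G19} S. Guillermou: \emph{Sheaves and symplectic geometry of
cotangent bundles}. Ast\'erisque \textbf{440} (2023); arXiv:1905.07341.

\bibitem[HP22]{HP22} A. Hirschi, N. Porcelli: \emph{Lagrangian
intersections and cuplength in generalised cohomology theories}.
arXiv:2211.07559.

\bibitem[H85]{H85} H. Hofer: \emph{Lagrangian embeddings and critical point
theory}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{2} (1985),
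407--462.

\bibitem[H88]{H88} H. Hofer: \emph{Lusternik--Schnirelman-theory for
Lagrangian intersections}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire
\textbf{5} (1988), 465--499.

\bibitem[I05]{I05} I. Izmestiev: \emph{Extension of colorings}. European J.
Combin. \textbf{26} (2005), 779--781.

\bibitem[Ji26]{Ji26} H. Jiao: \emph{A smooth Hamiltonian diffeomorphism
with two fixed points on $S^2\times S^2$}. arXiv:2609.33626.

\bibitem[JY26]{JY26} H. Jiao, H. Yuan: \emph{Hamiltonian diffeomorphisms
with one or two fixed points}. arXiv:2612.09909.

\bibitem[J20]{J20} X. Jin: \emph{Microlocal sheaf categories and the
$J$-homomorphism}. arXiv:2004.14270.

\bibitem[JT17]{JT17} X. Jin, D. Treumann: \emph{Brane structures in
microlocal sheaf theory}. arXiv:1704.04291.

\bibitem[KS90]{KS90} M. Kashiwara, P. Schapira: \emph{Sheaves on
Manifolds}. Springer, 1990.

\bibitem[KW07]{KW07} J. R. Klein, E. B. Williams: \emph{Homotopical
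intersection theory I}. Geom. Topol. \textbf{11} (2007), 939--977.

\bibitem[LS85]{LS85} F. Laudenbach, J.-C. Sikorav: \emph{Persistance
d'intersection avec la section nulle au cours d'une isotopie hamiltonienne
dans un fibr\'e cotangent}. Invent. Math. \textbf{82} (1985), 349--357.

\bibitem[MSi06]{MSi06} J. P. May, J. Sigurdsson: \emph{Parametrized
Homotopy Theory}. Amer. Math. Soc., 2006.

\bibitem[MS12]{MS12} D. McDuff, D. Salamon: \emph{$J$-holomorphic Curves
and Symplectic Topology}, 2nd ed. Amer. Math. Soc., 2012.

\bibitem[MV04]{MV04} P.-M. Moyaux, L. Vandembroucq: \emph{Lagrangian
intersections, critical points and Qcategory}. Math. Z. \textbf{246}
(2004), 85--103.

\bibitem[O26]{O26} OpenAI: \emph{Three fixed points on the symplectic
quadric threefold}. Preprint, 2026, github.com/openai/math.

\bibitem[RoS18]{RoS18} M. Robalo, P. Schapira: \emph{A lemma for microlocal
sheaf theory in the $\infty$-categorical setting}. Publ. Res. Inst. Math.
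Sci. \textbf{54} (2018), 379--391.

\bibitem[RS72]{RS72} C. P. Rourke, B. J. Sanderson: \emph{Introduction to
Piecewise-Linear Topology}. Springer, 1972.

\bibitem[R97]{R97} Yu. B. Rudyak: \emph{On analytical applications of
stable homotopy (the Arnold conjecture, critical points)}.
arXiv:dg-ga/9708008.

\bibitem[RO99]{RO99} Yu. B. Rudyak, J. Oprea: \emph{On the
Lusternik--Schnirelmann category of symplectic manifolds and the Arnold
conjecture}. Math. Z. \textbf{230} (1999), 673--678.

\bibitem[ST22]{ST22} R. Sadykov, S. Trunov: \emph{The minimal number of
critical points of a smooth function on a closed manifold and the ball
category}. arXiv:2208.09939.

\bibitem[SST02]{SST02} H. Scheerer, D. Stanley, D. Tanr\'e: \emph{Fibrewise
construction applied to Lusternik--Schnirelmann category}. Israel J. Math.
\textbf{131} (2002), 333--359.

\bibitem[Sch98]{Sch98} M. Schwarz: \emph{A quantum cup-length estimate for
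symplectic fixed points}. Invent. Math. \textbf{133} (1998), 353--397.

\bibitem[Si87]{Si87} J.-C. Sikorav: \emph{Probl\`emes d'intersections et de
points fixes en g\'eom\'etrie hamiltonienne}. Comment. Math. Helv.
\textbf{62} (1987), 62--73.

\bibitem[Sin79]{Sin79} W. Singhof: \emph{Minimal coverings of manifolds
with balls}. Manuscripta Math. \textbf{29} (1979), 385--415.

\bibitem[St62]{St62} J. Stallings: \emph{The piecewise-linear structure of
Euclidean space}. Proc. Cambridge Philos. Soc. \textbf{58} (1962),
481--488.

\bibitem[Sv66]{Sv66} A. S. \v Svarc: \emph{The genus of a fiber space}.
Amer. Math. Soc. Transl. \textbf{55} (1966), 49--140.

\bibitem[T68]{T68} F. Takens: \emph{The minimal number of critical points
of a function on a compact manifold and the Lusternik--Schnirelman
category}. Invent. Math. \textbf{6} (1968), 197--244.

\bibitem[Wa71]{Wa71} C. T. C. Wall: \emph{Geometrical connectivity I}. J.
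London Math. Soc. (2) \textbf{3} (1971), 597--604.

\bibitem[We84]{We84} A. Weinstein: \emph{$C^0$ perturbation theorems for
symplectic fixed points and Lagrangian intersections}. S\'eminaire
sud-rhodanien de g\'eom\'etrie III, Hermann, Paris, 1984, 140--144.

\bibitem[Z63]{Z63} E. C. Zeeman: \emph{Seminar on Combinatorial Topology}.
IH\'ES, 1963--66.

\end{thebibliography}

\end{document}
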